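\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\K{\mathbb{K}}
\def\T{\mathbb{T}}
\def\cO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cZ{\mathcal{Z}}
\def\cV{\mathcal{V}}
\def\cA{\mathcal{A}}
\def\cL{\mathcal{L}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[The Verlinde theory of a point]{The Verlinde theory of a point and $p$-adic string $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Verlinde field theory of every simple, simply connected compact Lie group, at every level, to a fully local two-dimensional theory over $p$-adic $K$-theory. The construction is twisted string topology of classifying spaces, which we prove to be self-dual at nondegenerate twistings. We determine the boundary conditions up to thick closure, and show that the value on a point remembers the modular anomalies $h_\lambda-c/24$ modulo $\Z_{(p)}$. It follows that at no positive level do these theories come from uncompleted $K$-theory. For finite groups, the method shows that permutation modules generate all finite representations over $p$-adic $K$-theory.
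\end{abstract}

The Verlinde ring $V_k(G)$ of a simple, simply connected compact Lie group $G$ is a Frobenius algebra over the integers. Freed, Hopkins and Teleman \cite{fht1} identified it with a twisted equivariant $K$-group of $G$. In \cite{fht2} they used this description to construct a field theory of circles and surfaces, and asked whether the construction can be continued down to points. Over $\C$ the Verlinde algebra is semisimple, and some extension exists for trivial reasons. The difficulty lies at the primes where $V_k(G)$ is ramified.

Kriz and Westerland \cite{kw} came to a related question from string topology. A completion of $V_k(G)$ is the twisted $K$-theory of the free loop space $LBG$. They asked whether string topology in twisted $K$-theory could yield a self-dual field theory, that is, one with both a unit and a counit. For closed manifolds they showed that the handle operator is zero. For $BG$ they recovered the Verlinde product from the construction of Gruher and Salvatore \cite{gs}, and left the coproduct open.

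\vspace{3mm}
We answer both questions over $p$-adic $K$-theory $E$, for every prime $p$. Following Lurie \cite[\S4.2]{lu}, we regard the string topology of a space as the field theory generated by the group algebra of its loop space. For $BG$ and $\tau\in H^4(BG;\Z)$, this is a twisted group algebra $A^\tau(G)$. We prove that for any compact Lie group, a nonzero $A^\tau(G)$ is fully dualizable exactly when $\tau$ is nondegenerate (Theorem \ref{tdual}). Summing over centralizers of elements of order prime to $p$ gives an algebra $\cV_k(G)$, and an oriented field theory with
\[
\text{point}\mapsto\cV_k(G),\qquad
\pi_0(\text{circle})=V_k(G)\otimes\pi_0E,\qquad
\Sigma_g\mapsto\sum_\lambda S_{0\lambda}^{2-2g}.
\]
The whole Verlinde ring appears, with its Frobenius form (Theorem \ref{tver}).

The point turns out to know more than the Frobenius algebra. Let $h_\lambda$ be the conformal weight of the label $\lambda$, and let $c$ be the central charge. We prove that
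\[
\lambda\text{ supports a boundary condition}
\quad\Longleftrightarrow\quad
h_\lambda-\frac{c}{24}\in\Z_{(p)},
\]
and that the Morita class of $\cV_k(G)$ determines the numbers $h_\lambda-c/24$ modulo $\Z_{(p)}$. Thus the modular $T$-matrix, which belongs to three-dimensional Chern--Simons theory, is visible in this two-dimensional reduction. It is also an obstruction: for $k\geq1$, no smooth and proper algebra over uncompleted $K$-theory gives rise to $\cV_k(G)$ at all primes (Theorem \ref{tanom}).

The same phenomenon explains the ``uninhabited regions'' which Treumann \cite{tr} noticed in the representation theory of finite groups over $E$. We prove that permutation modules generate all finite representations of any finite group (Theorem \ref{tfin}). Mathew, in the appendix to \cite{tr}, had treated the group of order $p$.

\vspace{3mm}
For finite groups, smoothness of $E[G]$ is the Tate vanishing theorem of Greenlees and Sadofsky \cite{grs}; this interpretation is explained in \cite{tr} and developed much further in \cite{hl}. For $G=Sp(1)$ our algebras are forms of $K/m$. The Hochschild theory of $K/p$ was studied in \cite{bl,an,ba}, and the Azumaya property of $K/2$ goes back to \cite{bl}. Fully local Chern--Simons theories over $\C$ are constructed in \cite{fhlt,fst}, and modular functors are realized in $K$-theory in \cite{kl}. String topology of $BG$ in ordinary homology, which has infinite-dimensional state spaces, is the subject of \cite{cm,hel}. Several of our arguments are modelled on matrix factorizations, in particular on Kn\"orrer periodicity and on Dyckerhoff's treatment of isolated singularities \cite{dy}. The passage from algebras to field theories uses the cobordism hypothesis as formulated in \cite{lu}.

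\vspace{3mm}
Section \ref{s1} treats tori, to which most later arguments reduce. Section \ref{s2} proves self-duality in general. Section \ref{s3} constructs the trace and computes the Frobenius form, and Section \ref{s4} assembles the Verlinde theory. Boundary conditions and the modular anomaly are studied in Section \ref{s5}, and finite groups in Section \ref{s6}. Section \ref{s7} records what remains open. The formal facts we use are collected as (A1)--(A5) in the Appendix.

\section{The case of a torus}\label{s1}

Fix a prime $p$ and an algebraic extension $\kappa$ of $\mathbb{F}_p$, with ring of Witt vectors $\cO$. Let $E$ be the $p$-complete $K$-theory spectrum with $\pi_*E=\cO[u^{\pm1}]$. We work in the category $\cM$ of $p$-complete $E$-modules, so tensor products and colimits are completed. We write $E[X]$ for the chains on a space $X$.

Fix an algebraic closure $\K$ of $\cO[1/p]$, and an embedding in $\K$ of the complex algebraic numbers. For a compact Lie group $G$, put $R_G=E^0(BG)$. This is the completion of $R(G)\otimes\cO$ at $p$ and the augmentation ideal. Its elements can be evaluated, with values in $\K$, at elements of $G$ of $p$-power order.

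A class $\tau\in H^4(BG;\Z)$ determines a category $\Loc^\tau(BG)$ of twisted local systems of $E$-modules. It is the category of modules over an algebra $A=A^\tau(G)$, whose homotopy is the twisted $E$-homology of $G$; see (A1). We use the following terms.
\begin{itemize}
\item A module $M$ is \emph{finite} if each $\pi_nM$ is finitely generated over $\cO$.
\item It is \emph{small} if $\Hom(M,-)$ preserves colimits, as a functor to $\cM$.
\item It is \emph{built from} a family of modules if it lies in the thick subcategory they generate.
\end{itemize}
The algebra $A$ is always finite, or \emph{proper}. It is \emph{smooth} if it is small as a bimodule. Its \emph{center} $\cZ(A)$ is the endomorphism algebra of this bimodule. The ring $R_G$ acts on all modules through a homomorphism $R_G\to\pi_0\cZ(A)$.

\vspace{3mm}
Let $T$ be a torus of rank $r$. Write $\Lambda=\pi_1T$ for the kernel of $\exp$, and $T^\vee$ for the dual torus. A twisting on $BT$ is an integral quadratic form $q$ on $\Lambda$. Its bilinear form
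\[
b(\mu,\nu)=q(\mu+\nu)-q(\mu)-q(\nu)
\]
defines maps $b:\Lambda\to\Lambda^*$ and $b:T\to T^\vee$. We call the twisting \emph{nondegenerate} if $\det b\neq0$. In that case $F=\ker(T\to T^\vee)$ is finite, and $F_p$ denotes its $p$-primary part. For a general compact Lie group, all these notions refer to a maximal torus.

Let $x_1,\dots,x_r\in R_T$ be the Euler classes of a basis of characters, and let $i:*\to BT$ be the base point. The cofiber sequences $S(L)_+\to S^0\to S^L$ and the Thom isomorphism give
\begin{equation}\label{ekos}
\one/x_1\otimes\dots\otimes\one/x_r\simeq\Sigma^ri_!E\simeq i_*E
\end{equation}
in untwisted local systems on $BT$. In particular the stalk of an untwisted system $N$ is $\Gamma(BT;N)/(x_1,\dots,x_r)$. Hence $\Gamma(BT;-)$ is conservative.

\begin{proposition}\label{ptor}
Let $\tau$ be a nondegenerate twisting on $BT$. Then
\[
\pi_*\cZ(A)=V_T[u^{\pm1}],\qquad V_T=R_T/(e^{b\mu}-1:\mu\in\Lambda),
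\]
and every finite $A$-module is small.
\end{proposition}

\begin{proof}
The transgression of $\tau$ to $LBT=T\times BT$ is $b\in H^1(T)\otimes H^2(BT)$. By (A1), $\cZ(A)$ is therefore the spectrum of chains on $T$ with coefficients in a local system $\cL$ of free rank one $E^{BT}$-modules, with monodromy $e^{\pm b\mu}$ along $\mu$. The homology of $T$ with these coefficients is the Koszul homology of the $r$ elements $e^{b\mu}-1$, for $\mu$ in a basis. The quotient $V_T$ is the group ring of the $p$-part of $\Lambda^*/b\Lambda$, so it is finite over $\cO$. These elements thus form a regular sequence in the regular local ring $R_T$, and the first assertion follows.

Let $M$ be finite. The ring $R_T$ acts on $M/p$ through the Artinian local ring $V_T/p^2$, so for some $n$ every $x_j^n$ acts as zero. Then $M/p$ is a retract of $M/p\otimes\bigotimes_j\one/x_j^n$. By \eqref{ekos}, this is built from $M/p\otimes i_!E=i_!i^*(M/p)$, and hence from $A$. Now apply (A2).
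\end{proof}

For a torus $S$, let $q_0$ be the hyperbolic twisting on $B(S\times S^\vee)$, given by the pairing of the two lattices. It vanishes on $j:BS^\vee\to B(S\times S^\vee)$.

\begin{lemma}\label{lhyp}
For the twisting $nq_0$, $n\neq0$, the module $P=j_!\one$ is a small generator, and
\[
\pi_*\End(P)=\big(R_{S^\vee}/(e^{n\mu}-1:\mu\in\pi_1S)\big)[u^{\pm1}].
\]
In particular, for $n=\pm1$ it gives a Morita equivalence between $A$ and $E$.
\end{lemma}

\begin{proof}
The stalk of $P$ is $E[S]$, so $P$ is small by Proposition \ref{ptor}. It generates because $\Hom(P,M)=\Gamma(BS^\vee;j^*M)$ is conservative. By (A1), $\End(P)$ is the spectrum of chains on $S$ with coefficients in a local system of free rank one $E^{BS^\vee}$-modules, with monodromy $e^{\pm n\mu}$. The same Koszul computation applies.
\end{proof}

\section{Self-duality for compact Lie groups}\label{s2}

\begin{theorem}\label{tdual}
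Let $G$ be any compact Lie group and $\tau\in H^4(BG;\Z)$. If $\tau$ is nondegenerate, then every finite $A^\tau(G)$-module is small, and $A^\tau(G)$ is smooth and proper. If $\tau$ is degenerate and $A^\tau(G)\neq0$, then $A^\tau(G)$ is not smooth.
\end{theorem}

\begin{proof}
Suppose that $\tau$ is nondegenerate and $M$ is finite. Let $N$ be the normalizer of a maximal torus $T$. The restriction of $M$ to $BT$ is small by Proposition \ref{ptor}. We have
\[
\Hom_{BN}(M,-)=\Hom_{BT}(M,-)^{h(N/T)},
\]
and homotopy fixed points of a finite group preserve colimits in $\cM$ \cite{grs,hl}. So the restriction of $M$ to $BN$ is small.

Let $f:BN\to BG$. The functor $f_!$ preserves smallness, because $f^*$ preserves colimits. The Becker--Gottlieb transfer gives maps $\one\to f_!\one\to\one$ whose composite on stalks is $\chi(G/N)=1$. Thus $M$ is a retract of $M\otimes f_!\one=f_!f^*M$, and is small. Applying this to $G\times G$ with the nondegenerate twisting $(\tau,-\tau)$ shows that $A$ is smooth.

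Now suppose that $A$ is smooth and $\tau$ is degenerate. Choose a circle $S\subset T$ tangent to the radical of $b$. Then $\tau$ vanishes on $f:BS\to BG$. The finite module $M=f_!\one$ is small by (A2), so $\End(M)$ is finite. Hence the Euler class $x\in R_S$ acts nilpotently on $\pi_*\End(M)/p$.

By (A1), $\End(M)$ is the homotopy $S$-fixed points of the twisted chains on the finite $S$-complex $G/S$. After reducing modulo $p$ and inverting $x$, the cells with finite isotropy contribute nothing. So the contribution of each component of the fixed set must vanish. One component is $Y=Z/S$, where $Z$ is the identity component of the centralizer of $S$.

The twisting on $Y\times BS$ has a component $\sigma\in H^3(Y)$ and a component in $H^1(Y)\otimes H^2(BS)$. The latter pulls back under $T\to Y$ to the restriction of $b$, which is zero. Since $H^1(Y)\to H^1(T)$ is injective, this component vanishes. The contribution of $Y$ is therefore $E^\sigma_*(Y;\Z/p)((x))$, and so $E_*^\sigma(Y)=0$. The Gysin sequence of $Z\to Y$ gives $A^\tau(Z)=0$. There is an algebra map $A^\tau(Z)\to A$, so $A=0$.
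\end{proof}

By (A4), every nondegenerate twisting thus gives a framed field theory which is defined on points and on all framed surfaces, including closed ones.

\section{The trace and the Frobenius form}\label{s3}

Call $(H,\tau)$ \emph{admissible} if $H$ is connected, $\pi_1H$ is torsion-free and $\tau$ is nondegenerate. Let $d=\dim H$, let $T$ be a maximal torus of rank $r$, and let $W$ be the Weyl group. Then $R_H=R_T^W$. Centralizers of elements of $H$ are connected, so $W$ acts freely on the set $F_p^{reg}$ of elements of $F_p$ on which no root is trivial. Put
\[
V_H=R_H/\{f: f(t)=0\text{ for all }t\in F_p^{reg}\}.
\]

The Hochschild homology $HH(A)$ is the spectrum of twisted chains on $LBH=H\times_HEH$. The twisting is canonically trivial on the constant loops, whose normal bundle is the adjoint representation $\mathfrak h$. Since $H^3(BH;\Z)=0$, this bundle is $Spin^c$. Collapsing onto a neighborhood of the constant loops and applying a Thom class gives a trace
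\[
\epsilon_H:HH(A)\to\Sigma^dE.
\]
For a torus we use the suspension class of an orientation. In general, restriction along $i:BT\to BH$ gives
\begin{equation}\label{eD}
\epsilon_H\circ Li_*=D\cdot\epsilon_T,
\end{equation}
where $D\in R_T$ is the Euler class of $\mathfrak h/\mathfrak t$. For a $Spin^c$ structure with determinant character $\delta$, we have $D=\pm e^{\delta/2}\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2})$. We may multiply the Thom class by any unit of $R_H$. So we may arrange that $D$ is any prescribed anti-invariant unit multiple of $\prod_{\alpha>0}(1-e^{-\alpha})$.

\begin{proposition}\label{ptrace}
For admissible $(H,\tau)$, the trace induces an equivalence of bimodules $A\simeq\Sigma^dA^\vee$, and $\pi_*\cZ(A)=V_H[u^{\pm1}]$. If $d$ is even, $\epsilon_H$ lifts to an $S^1$-invariant trace, and so defines an oriented field theory with value $A$ on a point.
\end{proposition}

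\begin{proof}
The trace gives a bimodule map $A\to\Sigma^dA^\vee$. Twisted Poincar\'e duality on the manifold $H$ is an equivalence $\Sigma^dA^\vee\simeq A$ of left modules. It takes the restriction of $\epsilon_H$ to a unit multiple of the class of the identity element. So the bimodule map is an equivalence. It follows that
\[
\cZ(A)\simeq\Sigma^d\Hom_{A\otimes A^{op}}(A,A^\vee)=\Sigma^dHH(A)^\vee,
\]
which is the twisted cohomology of $LBH$, shifted by $d$.

By \cite[\S4]{fht1}, the twisted equivariant $K$-theory of $H$ vanishes in degree $d+1$. In degree $d$ it is the quotient of $R(H)$ by the characters which vanish on the regular elements of $F$. By the completion theorem \cite{la}, the twisted $E$-cohomology of $LBH$ is obtained by tensoring with $\cO$ and completing at $p$ and the augmentation ideal. This selects the elements of $p$-power order. Thus $\pi_1\cZ(A)=0$, and $\pi_0\cZ(A)\cong V_H$ as an $R_H$-module. The unit generates this module because $R_H$ is local.

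If $d$ is even, the homotopy of $HH(A)^\vee$ is even. The homotopy fixed point spectral sequence for $S^1$ then collapses, so $\epsilon_H$ lifts. Now use Theorem \ref{tdual} and (A4).
\end{proof}

Assume that $d$, and hence $r$, is even. The Frobenius algebra of the theory is $V_H$, with a counit of the form $a\mapsto\sum\theta_ta(t)$, summed over $t\in F_p^{reg}/W$.

\begin{theorem}\label{tform}
We have $\theta_t=(-1)^{r/2}D(t)^2/\det b$.
\end{theorem}

\begin{proof}
The pairing on $\pi_0HH(A)$ is $\langle x,y\rangle=\chi_{\Delta_!\one}(x\otimes\bar y)$, where the bar denotes loop reversal; see (A3) and (A4). Distinct eigenlines of $V_H$ in $\pi_0HH(A)\otimes\K$ are orthogonal. If $y$ spans the eigenline of $t$, the corresponding idempotent is $\epsilon_H(y)y/\langle y,y\rangle$. So
\begin{equation}\label{etheta}
\theta_t=\epsilon_H(y)^2/\langle y,y\rangle.
\end{equation}

\emph{Hyperbolic tori.} Let $\T=S\times S^\vee$ with the twisting $q_0$, and let $P\in\Loc^{-q_0}(B\T)$ be as in Lemma \ref{lhyp}. Since $V_\T=\cO$, we have $\chi_P=n\epsilon_\T$ for some $n\in\cO$. This is a unit, because $P$ is a Morita equivalence.

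Both $\chi_P$ and $\epsilon_\T$ are defined over uncompleted $K$-theory. There the Koszul computation shows that the twisted $K^0$ of $LB\T$ is $\Z\epsilon_\T$. So $n$ is an integer which is a unit at every prime, and $n=\pm1$. A Morita equivalence preserves the pairing, so $\langle y,y\rangle=\chi_P(y)^2$. Hence $\theta=1$ for $\T$.

\emph{All tori.} The cohomological form of the computation in Proposition \ref{ptor} identifies the twisted cohomology of $LBT$ with $H^r(T;\pi_*\cL^{-1})$. Under this identification, $\epsilon_T$ is the class supported at the identity. Evaluating the coefficients at $t\in F_p$ kills the monodromy. It gives a map to $H^r(T;\K)=\K$ which takes $a\epsilon_T$ to $a(t)$. This is natural for isogenies. So if an isogeny $\phi:T_1\to T_2$ preserves the twistings, then
\begin{equation}\label{edeg}
L\phi^*\epsilon_{T_2}=a\,\epsilon_{T_1},\qquad
a(t)=\deg\phi\ \text{ when $t$ has $p$-power order and }\phi(t)=1.
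\end{equation}

Write $q(\mu)=\langle\mu,\beta\mu\rangle$ with $\beta:\Lambda\to\Lambda^*$, so that $b=\beta+\beta^t$. Define
\[
\phi:T\times T\to T\times T^\vee,\qquad\phi(x,y)=(x-y,\ \beta x+\beta^ty).
\]
Then $\phi^*q_0=(q,-q)$, $\deg\phi=\det b$, and $\phi(t,t)=1$ for $t\in F$. The diagonal $BT\to BT\times BT$ is the homotopy pullback of $j$ along $B\phi$. Trivializations of a twisting on $BT$ are unique up to homotopy, since $H^3(BT)=0$. Base change therefore gives $\Delta_!\one\simeq\phi^*P$, and so
\[
\chi_{\Delta_!\one}=L\phi^*\chi_P=\pm L\phi^*\epsilon_{T\times T^\vee}.
\]

Choose $x_t$ in the eigenline of $t$ with $\epsilon_T(x_t)=1$. Loop reversal acts on $LBT=T\times BT$ by inversion on $T$, so it preserves $\epsilon_T$. By \eqref{edeg}, $\langle x_t,x_t\rangle=\pm\det b$, with a sign depending only on $r$. The hyperbolic form of rank $r$ has determinant $(-1)^{r/2}$ and $\theta=1$. This fixes the sign:
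\begin{equation}\label{etorus}
\langle x_t,x_t\rangle=(-1)^{r/2}\det b.
\end{equation}

\emph{The general case.} Let $t\in F_p^{reg}$ and $y=Li_*x_t$. Then $y$ lies in the eigenline of $t$, and $\epsilon_H(y)=D(t)\neq0$ by \eqref{eD}. By naturality, $\langle y,y\rangle$ is the value at $x_t\otimes\bar x_t$ of the character of $A^\tau(H)$, regarded as an $A^\tau(T)$-bimodule.

Pull back to $H$ the standard $T$-invariant Morse function on $H/T$. Its critical manifolds are the components of the normalizer of $T$, its minimum is $T$, and its negative bundles are complex. It filters the bimodule $A^\tau(H)$. By the Thom isomorphism and $H^3(BT)=0$, the subquotients are $(1\times w)^*\Delta_!\one$ for $w\in W$. Characters are additive, so
\[
\langle y,y\rangle=\sum_{w\in W}\langle x_t,w_*x_t\rangle.
\]
For $w\neq1$, the class $w_*x_t$ lies in the eigenline of $wt\neq t$, and the term vanishes. The theorem follows from \eqref{etheta} and \eqref{etorus}.
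\end{proof}

\section{Comparison with the Verlinde algebra}\label{s4}

In this section $\kappa=\overline{\mathbb{F}}_p$. For a simply connected group $\Gamma$ with a nondegenerate twisting, define
\[
\cA^\tau(\Gamma)=\prod_gA^\tau(Z_\Gamma(g)),
\]
where $g$ runs over the $W$-orbits of elements of $F$ of order prime to $p$. The factor $g=1$ is the string topology of $B\Gamma$ itself.

Let $G$ be simple and simply connected, of rank $n$ and dual Coxeter number $h^\vee$. Let $\iota\in H^4(BG;\Z)$ be the generator with $q(\xi)=|\xi|^2/2$, where short coroots have square length $2$. For $k\geq0$, put $m=k+h^\vee$ and
\[
\cV_k(G)=\cA^{m\iota}(G)\otimes\cA^{-h^\vee\iota}(G)=\cA^\tau(\Gamma),
\qquad\Gamma=G\times G,\quad\tau=(m\iota,-h^\vee\iota).
\]
The second factor is the opposite of the level zero theory. It does not depend on $k$, and its center is $E$. It cancels the degree shift and a sign.

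We recall the standard description of the Verlinde ring \cite{be,kac}. The regular $W$-orbits in $F$, for $(\Gamma,\tau)$, are represented by
\[
t_\lambda=\Big(\exp\frac{\lambda+\rho}{m},\ \exp\frac{\rho}{h^\vee}\Big),
\]
where $\lambda$ is a dominant weight of level at most $k$. Since $V_0(G)=\Z$, the ring $V_k(G)$ is the quotient of $R(\Gamma)$ by the characters vanishing at all $t_\lambda$. Its counit, the coefficient of the vacuum, is $a\mapsto\sum S_{0\lambda}^2a(t_\lambda)$. Let $D_\Gamma$ be the Weyl denominator. The Kac--Peterson formula at levels $k$ and $0$ gives
\begin{equation}\label{eS}
S_{0\lambda}^2=|D_\Gamma(t_\lambda)|^2/|F|=D_\Gamma(t_\lambda)^2/|F|.
\end{equation}
The last equality holds because $\Gamma$ has an even number of positive roots.

\begin{theorem}\label{tver}
For every $G$, $k$ and $p$, the algebra $\cV_k(G)$ is smooth and proper, and carries a nondegenerate $S^1$-invariant trace. It therefore defines a fully extended oriented two-dimensional field theory with values in $p$-complete $E$-algebras. The value on the circle has homotopy $V_k(G)\otimes\cO[u^{\pm1}]$, and its Frobenius algebra structure is the Verlinde one. In particular, a closed surface of genus $g$ has the value $\sum_\lambda S_{0\lambda}^{2-2g}$.
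\end{theorem}

\begin{proof}
Fix an element $g\in F$ of order $N$ prime to $p$. Its centralizer $H$ is connected and contains $T$.

We claim that $\pi_1H$ has no $p$-torsion. On a simple factor, conjugate $g$ to $\exp\xi$ with $\xi$ in the fundamental alcove. Let $s_0,\dots,s_n$ be the affine Dynkin labels of $\xi$, so that $\sum a_j^\vee s_j=1$, where the $a_j^\vee$ are the comarks. The torsion of the fundamental group of the centralizer has order $\gcd\{a_j^\vee:s_j\neq0\}$. All $Ns_j$ are integers, so this order divides $N$.

Thus $H$ has a connected cover $\tilde H$, of degree $N_g$ prime to $p$, with torsion-free fundamental group. The cover is a mod $p$ homology equivalence. It does not change $A$, $R_H$, $R_T$ or $F_p$, and it multiplies $\det b$ by $N_g^2$. The pair $(\tilde H,\tau)$ is admissible and has even dimension.

Next we identify the center. The ring $V_k(G)\otimes\cO$ is finite over $\cO$, so it is the product of its local factors. These are indexed by the $W$-orbits of the prime-to-$p$ parts $g$ of the $t_\lambda$. The stabilizer of $g$ in $W$ is the Weyl group $W_H$ of $H$. Hence $f\mapsto(s\mapsto f(gs))$ identifies the completion of $R(\Gamma)\otimes\cO=(R(T)\otimes\cO)^W$ at $g$ with $R_T^{W_H}=R_H$.

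For $s\in F_p$, a root is trivial on $gs$ exactly when it is trivial on both $g$ and $s$. So $gs$ is regular in $\Gamma$ exactly when $s$ is regular in $H$. The local factor at $g$ and the ring $V_{\tilde H}$ are therefore reduced, torsion-free quotients of $R_H$ with the same $\K$-points, and they coincide. If there are no such points, then the center of $A^\tau(H)$ vanishes and this factor is zero. By Proposition \ref{ptrace}, the center of $\cV_k(G)$ has homotopy $V_k(G)\otimes\cO[u^{\pm1}]$.

Finally, consider the function $s\mapsto N_gD_\Gamma(gs)$. It is anti-invariant under $W_H$. For a root $\alpha$ of $\Gamma$ which is not a root of $H$, the factor $1-e^{-\alpha}(gs)$ is a unit of $R_T$. So we can choose the trace on $A^\tau(\tilde H)$ for which $D$ is this function. The group $\Gamma$ has rank $2n$, and $\det b=(-1)^n|F|$. For $t_\lambda=gs$, Theorem \ref{tform} and \eqref{eS} give
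\[
\theta_s=\frac{(-1)^nN_g^2\,D_\Gamma(t_\lambda)^2}{N_g^2\,(-1)^n|F|}=S_{0\lambda}^2.\qedhere
\]
\end{proof}

\noindent{\bf Comment:} The handle operator of this theory has the eigenvalues $S_{0\lambda}^{-2}$, so it is injective. This contrasts with its vanishing for closed manifolds in \cite{kw}.

\section{Boundary conditions and the modular anomaly}\label{s5}

Let $(H,\tau)$ be admissible, of any dimension, and let $\kappa$ again be arbitrary. The boundary conditions of the theory are the dualizable $A$-modules. By Theorem \ref{tdual} and (A2), these are the finite modules.

Let $e_t\in V_H\otimes\K$ be the idempotent of $t\in F_p^{reg}/W$. The \emph{support} of a finite module $M$ is the set of $t$ for which $e_t$ is nonzero in $\pi_0\End(M)\otimes\K$. Equivalently, $t\in\supp M$ if every $f\in R_H$ acting as zero on $M$ satisfies $f(t)=0$. We call $t$ \emph{inhabited} if it lies in the support of some finite module.

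For $t=\exp\xi\in F$, put $q(t)=q(\xi)\in\Q/\Z$. This is well defined because $b(\xi,\Lambda)\subset\Z$. We will show that $q(t)$ is the only obstruction to being inhabited. The proof moves supports from one group to another until it reaches a single example.

\begin{lemma}\label{lmove}
Let $(H,\tau)$ and $(H',\tau')$ be admissible, and let $M$ be a finite $A^\tau(H)$-module.
\begin{enumerate}
\item Let $\Phi\in\Loc^{(-\tau,\tau')}(BH\times BH')$ be finite, and regard it as a functor. If $t\in\supp M$ and $(t,t')\in\supp\Phi$, then $\Phi M$ is finite and $t'\in\supp\Phi M$.
\item If $N$ is finite and $\supp M\subset\supp N$, then $M$ is built from $N$ and $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $\Phi A$ is finite, hence small. So the right adjoint $\Phi^R$ preserves colimits, and both functors preserve finite modules. In particular $\Phi^R\Phi$ is given by a finite bimodule.

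Let $\eta\in\pi_0\Hom(\id,\Phi^R\Phi)\otimes\K$ be adjoint to the idempotent $e_{(t,t')}$ of $\Phi$. It is nonzero. Apply the duality (A5) to $A\otimes A^{op}$. It gives $\zeta\in\pi_0\Hom(\Phi^R\Phi,\id)\otimes\K$ with $\zeta\eta\neq0$ in $V_H\otimes\K$. Since $\eta e_t=\eta$, we may rescale $\zeta$ so that
\begin{equation}\label{esplit}
\zeta\eta=e_t.
\end{equation}
Evaluating at $M$ shows that $\eta_M\neq0$. Its adjoint is the endomorphism $e_{t'}\Phi(e_t)$ of $\Phi M$. So $e_{t'}$ is nonzero on $\Phi M$, which proves (1).

For (2), take $H'$ trivial and $\Phi=\Hom(N,-)$, which has the same support as $N$. By (A5), $\Phi^RE$ is a suspension of $N$, so $\Phi^R\Phi M$ is built from $N$. Summing \eqref{esplit} over $t\in\supp M$ shows that $p^j\id_M$ factors through a module built from $N$, for some $j$. Now apply (A2).
\end{proof}

\begin{lemma}\label{lcircle}
For the circle with $q(x)=px^2$, the element $s=\exp(1/p)$, which has $q(s)=1/p$, is not inhabited.
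\end{lemma}

\begin{proof}
The twisting of the group algebra of a torus is trivial as a class in $H^3(T)$. So the Hurewicz map gives classes $v_\mu\in\pi_1A$, additive in $\mu\in\Lambda$ and natural in $(T,q)$.

Consider first $S^1\times S^1$ with the form $xy$. The homotopy of its algebra has the basis $1,v_1,v_2,v_1v_2$ over $\pi_*E$. Since the form vanishes on both factors, $v_1^2=v_2^2=0$. By Lemma \ref{lhyp}, the algebra is $\End_E(E\oplus\Sigma E)$. Now $v_1,v_2$ are a basis of the odd $2\times2$ matrices, and both have square zero. So one is strictly upper triangular and the other strictly lower triangular, each with a unit entry. Hence $(v_1+pv_2)^2=apu$ with $a\in\cO^\times$.

The homomorphism $x\mapsto(x,px)$ pulls $xy$ back to $px^2$. It embeds the homotopy of our algebra $A$, taking the odd generator $v$ to $v_1+pv_2$. Therefore
\[
\pi_*A=\cO[u^{\pm1}][v]/(v^2-apu).
\]
Every nonzero homogeneous element of this ring is a unit times a power of $v$. So every finitely generated graded module has a finite free resolution of length at most one, and every finite $A$-module is built from $A$.

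The Euler class of the circle acts as zero on $A=i_!E$. It therefore acts nilpotently on every finite module. It does not vanish at $s$, so $s$ is not inhabited.
\end{proof}

\begin{theorem}\label{tbrane}
Let $(H,\tau)$ be admissible. An element $t\in F_p^{reg}$ is inhabited if and only if $q(t)=0$. Every finite module is built from $A$ and the modules $\gamma_!\one$, where $\gamma:B\langle t\rangle\to BH$ runs over the inhabited elements.
\end{theorem}

\begin{proof}
First let $H=T$, and suppose that $t=\exp\xi$ has $q(t)=0$. Put $C=\langle t\rangle$. The form $q$ is integral on $\Lambda+\Z\xi$, so $\tau$ is pulled back along $\pi:BT\to B(T/C)$. In particular $\gamma^*\tau=0$, and base change identifies $\gamma_!\one$ with the pullback of the free module on $B(T/C)$.

The restriction of this module to $BC$ is constant, with the nonzero free stalk $E[T/C]$. So any $f\in R_T$ which acts as zero on $\gamma_!\one$ restricts to zero in $R_C$. Hence $t\in\supp\gamma_!\one$.

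Conversely, suppose that $t\in\supp M$ and $q(t)\neq0$. The order of $q(t)$ is a power of $p$, so $jq(t)=1/p$ for some $j\geq1$. The external power $M^{\boxtimes j}$ on $BT^j$ has endomorphism algebra $\End(M)^{\otimes j}$. Its support therefore contains $\mathbf t=(t,\dots,t)$.

Give $T^j\times S^1$ the form $(-q,\dots,-q,px^2)$. This vanishes at $(\mathbf t,s)$, with $s$ as in Lemma \ref{lcircle}. By the first part of the proof, $(\mathbf t,s)$ lies in the support of a finite $\Phi$. Lemma \ref{lmove} then shows that $s$ is inhabited, a contradiction.

Now let $H$ be general, and $i:BT\to BH$. Both $i^*$ and $i_!$ are given by the finite kernel $\Phi$ obtained by pushing $\one$ forward along the graph of $i$. Since $\pi_1H$ is torsion-free, $R(T)$ is free over $R(H)$ and $K^0(H/T)=R(T)\otimes_{R(H)}\Z$ \cite{pi}. So $i_*\one$ is a sum of copies of $\one$, indexed by a basis of $R_T$ over $R_H$. Thus
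\[
\pi_0\End(\Phi)=\pi_0\Gamma(BT;i^*\Delta^*\Delta_!\one)=V_H\otimes_{R_H}R_T.
\]
It follows that $(t,t)\in\supp\Phi$ for every $t\in F_p^{reg}$. By Lemma \ref{lmove}(1), $t$ is inhabited for $H$ exactly when it is inhabited for $T$. In that case it lies in the support of $\gamma_!\one$ on $BH$. The last assertion follows from Lemma \ref{lmove}(2).
\end{proof}

We return to the Verlinde theory, with $\kappa=\overline{\mathbb{F}}_p$. The $\K$-points of its center are the labels $\lambda$. Their modular anomalies are
\[
a_\lambda=h_\lambda-\frac{c}{24}=\frac{|\lambda+\rho|^2}{2(k+h^\vee)}-\frac{|\rho|^2}{2h^\vee},
\]
and the modular matrix $\mathsf T$ is diagonal with entries $e^{2\pi ia_\lambda}$ \cite[Chapters 12, 13]{kac}.

\begin{theorem}\label{tanom}
\leavevmode
\begin{enumerate}
\item The label $\lambda$ lies in the support of a finite $\cV_k(G)$-module if and only if $a_\lambda\in\Z_{(p)}$.
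\item A Morita equivalence between $\cV_k(G)$ and $\cV_{k'}(G')$ induces a bijection $\lambda\mapsto\lambda'$ of labels with $a_\lambda-a_{\lambda'}\in\Z_{(p)}$.
\item Let $B$ be an algebra over uncompleted $K$-theory which is smooth and proper in the ordinary sense. If $\cV_k(G)$ is Morita equivalent to $B\otimes_KE$, then all $a_\lambda$ lie in $\Z_{(p)}$. For every $k\geq1$, there is a prime for which no such $B$ exists.
\end{enumerate}
\end{theorem}

\begin{proof}
By the definition of $\tau$, we have $q(t_\lambda)=a_\lambda$ modulo $\Z$. Write $t_\lambda=gs$ as in Section \ref{s4}. The quadratic form $q$ on $F$ splits over the primes, so $q(s)$ is the $p$-primary part of $a_\lambda$. Passing to a cover of degree prime to $p$ does not change $q(s)$. Thus (1) follows from Theorem \ref{tbrane}.

An invertible bimodule is finite, and both centers map isomorphically to its endomorphism ring. So its support is the graph of a bijection $\lambda\mapsto\lambda'$. It is a module for twistings of the form $(-\tau,\tau')$, so Theorem \ref{tbrane} gives (2).

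For (3), put $B'=B\otimes_KE$. Under the Morita equivalence, $B'$ corresponds to a finite module $M$ with endomorphism algebra $B'^{op}$. The ring $\pi_0\cZ(B')[1/p]$ is a product of fields, so the kernel of its map to $\pi_0B'[1/p]$ is generated by an idempotent $e$.

Since $B'$ is a compact bimodule before completion, $\cZ(B')[1/p]$ is the endomorphism algebra of the uncompleted bimodule $B'[1/p]$. The idempotent $e$ acts as zero on the homotopy of this bimodule, so $e=0$. Hence $M$ has full support, and (1) applies.

Finally, suppose that all $a_\lambda$ are integers. Then $\mathsf T=1$, and the relation $(S\mathsf T)^3=S^2$ gives $S=1$. All $S_{0\lambda}$ are positive, so the vacuum is the only label. For $k\geq1$ this happens only for $E_8$ at level $1$, where $a_0=-1/3$. So some $a_\lambda$ is not an integer, and we may take any prime dividing its denominator.
\end{proof}

\noindent{\bf Example:} The Verlinde algebra of $E_8$ at level $1$ is $\Z$, as for the trivial theory. At $p=3$, the algebra $\cV_1(E_8)$ is nevertheless not Morita equivalent to $E$. The point detects the central charge $c=8$.

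\section{The case of a finite group}\label{s6}

Here $\kappa$ is arbitrary and the twisting is zero.

\begin{theorem}\label{tfin}
Let $G$ be a finite group. Every finite $E[G]$-module is built from the permutation modules $E[G/C]$, where $C$ is a cyclic $p$-subgroup.
\end{theorem}

\begin{proof}
The ring $R_G\otimes\K$ consists of the class functions on elements of $p$-power order. So the transfers from cyclic $p$-subgroups generate an ideal of $R_G$ containing a power $p^j$. For a finite module $M$, the map $p^j\id_M$ then factors through a sum of modules $\mathrm{Ind}_C^G\mathrm{Res}^G_CM$. By Theorem \ref{tdual} and (A2), it suffices to treat a cyclic group $C$ of order $n=p^a$.

We identify this case with that of a torus. Regard $C$ as a subgroup of $S^1$, and give $T=S^1\times S^1$ the form $nxy$. This is the pullback of $xy$ along $(x,y)\mapsto(nx,y)$, so it is trivialized on $f:BC\times BS^1\to BT$. Let $\pi:BC\times BS^1\to BC$ be the projection, and put $\Psi=f_!\pi^*$.

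The module $\Psi(E[C])$ is the small generator $P$ of Lemma \ref{lhyp}. Its endomorphisms are the twisted chains on the first circle, and $E[C]\to\End(P)$ is induced by the inclusion of $C$ in that circle. The coefficient system is the pullback, along the $n$-fold cover, of a system with monodromy $e^{\pm y}$. So the points of $C$ represent the classes $e^{jy}$, for $j$ modulo $n$. These form a basis of $R_{S^1}/(e^{ny}-1)$. Hence $\Psi$ is an equivalence of categories.

By Theorem \ref{tbrane}, the number of inhabited points is the number of pairs $(i,j)\in(\Z/n)^2$ with $ij=0$. On the other side, the center of $E[C]$ has $\pi_0=R_C[C]$. Its $\K$-points are the pairs $(t,\psi)$ of an element and a character of $C$. For a subgroup $C'$, we have $\pi_0\End(E[C/C'])=R_{C'}[C/C']$. So the support of $E[C/C']$ consists of the pairs with $t\in C'$ and $\psi|_{C'}=1$.

Together these supports cover all pairs with $\psi(t)=1$. The number of such pairs equals the number of inhabited points. So every inhabited point lies in the support of a permutation module, and Lemma \ref{lmove}(2) finishes the proof.
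\end{proof}

\noindent{\bf Comment:} In \cite[\S1]{tr}, the minimal primes of the center of $E[G]$ are described by pairs $(t,L)$. Here $t$ has $p$-power order and $L$ is an irreducible representation of its centralizer. Treumann observes that permutation modules are supported only where $t$ acts trivially on $L$, and predicts the same for all finite modules. Theorem \ref{tfin} confirms this prediction.

\section{Concluding remarks}\label{s7}

Theorems \ref{tver} and \ref{tanom} locate the Verlinde theory of a point. It exists over $p$-adic $K$-theory at every prime, and the modular anomaly prevents these theories from being assembled into one with values in algebras over $K$. This does not exclude an integral theory in a larger target, or an unrelated extension of the same Frobenius algebra. Over $\C$, an enlargement of the target is what makes the construction of \cite{fst} possible.

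Our theories are defined on the full bordism $(\infty,2)$-category, so they give operations for families of surfaces. These operations depend on the $S^1$-invariant lift of the trace, which we chose arbitrarily. We have not compared them with the bundles of conformal blocks. Nor have we compared the coproduct with the limit of the finite-dimensional coproducts considered in \cite{kw}.

\section{Appendix: Some foundations}\label{app}

\noindent{\bf (A1) Twisted local systems.}
Line bundles give an infinite loop map $K(\Z,3)\to Pic(E)$ \cite{abg}. Hence $\tau:X\to K(\Z,4)$ determines a local system of invertible $\cM$-linear categories, and $\Loc^\tau(X)$ is its category of sections. Twistings add under tensor product. Pullback has adjoints $f_!$ and $f_*$ satisfying base change, and $f_!$ satisfies the projection formula. We write $\Gamma(X;-)$ for sections of an untwisted system.

For $i:*\to BG$, the stalk functor is monadic. So $\Loc^\tau(BG)$ is the category of modules over $A=i^*i_!E$, the Thom spectrum of the twisting on $G$. The dual category is $\Loc^{-\tau}(BG)$. Thus colimit-preserving linear functors are given by kernels on products, and the identity has the kernel $\Delta_!\one$.

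If $f^*\tau$ is trivialized for a map $f:Y\to X$, then $\End(f_!\one)=\Gamma(Y;f^*f_!\one)$. By base change, $f^*f_!\one$ is given by the fiberwise chains of $Y\times_XY\to Y$, twisted by the difference of the two trivializations. For the diagonal of $X=BG$, this gives
\[
\cZ(A)=\Gamma(X;\Delta^*\Delta_!\one),\qquad HH(A)=\operatorname{colim}_X\Delta^*\Delta_!\one.
\]
The second is the spectrum of chains on $LX$, twisted by the transgression of $\tau$; see \cite{ccry}. The trivialization on constant loops is pulled back from $K(\Z,4)$, where it is unique up to homotopy. It is therefore compatible with pullbacks, products and loop reversal.

\vspace{2mm}
\noindent{\bf (A2) Small modules.}
A module $M$ is small, or equivalently dualizable over $A$, if and only if $M/p$ is built from $A$. Indeed, reduction modulo $p$ detects equivalences in $\cM$, and preserves colimits as a functor to spectra. So smallness means that $M/p$ is compact. The category has the compact generator $A/p$, and the claim follows.

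Consequently a small module is finite, and $\Hom(M,N)$ is finite if $M$ is small and $N$ is finite. If $A$ is smooth and $M$ is finite, then $M/p=A/p\otimes_AM$ is built from $A\otimes M$, so $M$ is small.

Suppose that $M$ is small, and that $p^j\id_M$ factors through an object of a thick subcategory containing $A$. Then $M$ belongs to that subcategory, because in the Verdier quotient $p^j$ is both invertible and zero on $M$.

\vspace{2mm}
\noindent{\bf (A3) Characters.}
A finite $N\in\Loc^{-\tau}(BG)$ defines a functor $N\otimes_A-$ to $\cM$ whose right adjoint preserves colimits. It therefore induces a map $\chi_N:HH(A)\to E$. A homomorphism $f$ of groups induces $Lf_*$ on Hochschild homology, and $\chi_{f^*N}=\chi_N\circ Lf_*$ by the projection formula. Characters are additive in cofiber sequences. See \cite{hss,ccry}.

\vspace{2mm}
\noindent{\bf (A4) Field theories.}
We use the following statements from \cite[\S\S2.4, 4.1, 4.2]{lu}. An algebra is fully dualizable in the Morita $(\infty,2)$-category exactly when it is smooth and proper, and it then defines a framed theory. An $S^1$-invariant trace $\epsilon:HH(A)\to E$ inducing $A\simeq A^\vee$ refines this to an oriented theory.

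The circle has the value $HH(A)$, which is identified with $\cZ(A)$ as an algebra, and the counit is $\epsilon$. The cylinder with two incoming circles is the product of $S^1$ with the evaluation interval. Its value is therefore the map induced on Hochschild homology by evaluation. This is the character of the diagonal bimodule, known as the Mukai pairing \cite{sh}. The identification $HH(A)\simeq HH(A^{op})$ used here is loop reversal.

\vspace{2mm}
\noindent{\bf (A5) Serre duality.}
Let $B$ be a proper algebra with $B\simeq\Sigma^dB^\vee$ as bimodules, and let $X$ be a small module. Write $X^*=\Hom_B(X,B)$. Then
\[
\Hom_B(X,Y)^\vee=(X^*\otimes_BY)^\vee=\Hom_B(Y,B^\vee\otimes_BX)\simeq\Sigma^{-d}\Hom_B(Y,X),
\]
naturally in $Y$. By the Yoneda lemma, the pairing is composition followed by a functional on $\End(X)$. If $d$ is even and $Y$ is finite, it follows that every nonzero $\eta\in\pi_0\Hom(X,Y)\otimes\K$ admits $\zeta\in\pi_0\Hom(Y,X)\otimes\K$ with $\zeta\eta\neq0$.

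\end{document}
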